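\documentclass{article}
\usepackage{amsmath,amssymb,fullpage}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newenvironment{proof}{\noindent{\bf Proof.}}{\hfill\rule{2mm}{2mm}\vskip 5pt}
\newcommand{\no}{\mathrm{no}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\res}{\mathrm{res}}

\begin{document}
\title{Early Stopping Broadcast with Any Number of Byzantine Parties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider deterministic broadcast among $n$ synchronous parties that can sign
their messages. Up to $t<n$ parties may be Byzantine, and the aim is to finish
quickly when the actual number $f$ of faulty parties is small. The classical lower
bound is $\min\{f+2,t+1\}$ rounds. The best upper bound known for arbitrary $t<n$
is $O(\min\{f^2,t+1\})$, and $O(f)$ was known only when a constant fraction of the
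parties is guaranteed to be reliable. We give two algorithms that work for every
$t<n$. The first has polynomial cost and stops within $8f+5$ rounds. The second has
cost exponential in $f$; it decides within the optimal $\min\{f+2,t+1\}$ rounds and
stops at most one round later. We also prove that this additional round is
necessary whenever $t\le n-2$ and $f<2t-n$.
\end{abstract}

\section{Introduction}

In the {\em Byzantine broadcast} problem, a sender must convey a value to a group
of $n$ parties so that all reliable parties end up with the same value, although up
to $t$ parties, possibly including the sender, behave arbitrarily. The problem goes
back to Pease, Shostak and Lamport~\cite{PSL,LSP}. With signatures it can be solved
for every $t<n$ in $t+1$ rounds, and in the worst case that many are
needed~\cite{DS}. Dolev, Reischuk and Strong~\cite{DRS} studied how much sooner one
can finish when only $f\le t$ parties actually fail, and proved a lower bound of
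$\min\{f+2,t+1\}$ rounds. Algorithms whose running time depends on $f$ in this way
are called {\em early stopping}.

In this paper we study early stopping when the faulty parties may form a majority.
For arbitrary $t<n$, the best known algorithm takes $O(\min\{f^2,t+1\})$
rounds~\cite{LN}. This leaves two questions. Are $O(f)$ rounds enough for every
$t<n$? Can the bound $f+2$ itself be reached? We answer both. Our approach resembles
the way Czyzowicz et al.~\cite{search} resolve conflicts among Byzantine robots
searching a line: silence is counted as a vote, and the time spent on a conflict is
exchanged for a new instance with fewer faulty participants.

\subsection{Communication and fault model}

\noindent{\em Parties and rounds.}
There are $n$ parties with known identities, and every two are joined by an
authenticated channel. A message sent in a round arrives by the end of that round.
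All algorithms are deterministic.

\vspace*{1.5mm}
\noindent{\em Faults and signatures.}
At most $t$ parties are {\em faulty}, and the others are {\em reliable}. The faulty
parties collude and may see the messages sent to them in a round before choosing
their own. As in~\cite{DS,AFRT}, signatures are ideal. Anyone can verify and
forward a signature, and the faulty parties can sign anything in one another's
names, but they can exhibit a signature of a reliable party only after receiving
it. Our upper bounds hold in every execution, so the faulty parties may be chosen
adaptively. Their actual number, denoted by $f$, is not known to the algorithm.

\subsection{Preliminaries and notation}

A designated {\em sender} $s$ has an input $x\in V=\{0,1\}^\ell$, where
$\ell\geq1$.

\begin{definition}[Broadcast]
An algorithm solves broadcast with $t$ faults if, whenever at most $t$ parties are
faulty, every reliable party irrevocably {\em decides} an element of
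$V\cup\{\bot\}$, all these decisions are equal ({\em agreement}), and they equal
$x$ if $s$ is reliable ({\em validity}).
\end{definition}

A party may keep sending messages after it decides. It {\em stops} in round $r$ if
it has decided by the end of that round and takes no further step.

\begin{definition}[Decision and Stopping Time]
$D(n,t,f)$ is the least $r$ such that, for some algorithm solving broadcast with
$t$ faults, every reliable party decides by round $r$ in every execution with at
most $f$ faulty parties. $S(n,t,f)$ is defined in the same way for stopping.
\end{definition}

For $t=n-1$ the largest number of faults leaves only one reliable party, and
agreement is then vacuous. Lower bounds are therefore stated for $t\le n-2$.

\subsection{Our results}

Section~\ref{sec:ub} contains the upper bounds. After describing the design
principles in Subsection~\ref{sec:design}, we give in Subsection~\ref{sec:tree} an
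algorithm that decides in the optimal number of rounds, for all $f$ simultaneously.
Its cost is exponential in $f$. In Subsection~\ref{sec:doubling} we give an
algorithm of polynomial cost that stops in $O(f+1)$ rounds. Table~\ref{t1} compares
them with earlier work.

\begin{table}[htb]
\caption{Deterministic broadcast with signatures and a possibly faulty majority.
Here $\varepsilon>0$ is a constant.}
\label{t1}
\begin{center}
\begin{tabular}{|l|c|c|c|}
\hline
 & Faults tolerated & Rounds to stop & Cost\\
\hline
Dolev and Strong~\cite{DS} & $t<n$ & $t+1$ & polynomial\\
Loss and Nielsen~\cite{LN} & $t<n$ & $O(\min\{f^2,t+1\})$ & polynomial\\
Deligios et al.~\cite{DKL} & $t<(1-\varepsilon)n$ & $O(f+1)$ & polynomial\\
\hline
Theorem~\ref{th:tree} & $t<n$ & $\min\{f+3,t+1\}$ & exponential in $f$\\
Theorem~\ref{th:doubling} & $t<n$ & $8f+5$ & polynomial\\
\hline
\end{tabular}
\end{center}
\end{table}

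In Section~\ref{sec:lb} we show that with a faulty majority, stopping takes
strictly longer than the bound of~\cite{DRS} suggests. Table~\ref{t2} gives the
resulting picture. The decision time is determined in all cases. The stopping time
is determined except for a gap of one round in the middle column.

\begin{table}[htb]
\caption{Decision and stopping times for $1\le t\le n-2$.}
\label{t2}
\begin{center}
\begin{tabular}{|l|c|c|c|}
\hline
 & $f<2t-n$ & $2t-n\le f\le t-2$ & $t-1\le f\le t$\\
\hline
$D(n,t,f)$ & $f+2$ & $f+2$ & $t+1$\\
\hline
$S(n,t,f)$, UB & $f+3$ & $f+3$ & $t+1$\\
$S(n,t,f)$, LB & $f+3$ & $f+2$ & $t+1$\\
\hline
\end{tabular}
\end{center}
\end{table}

\subsection{Related work}

Without signatures one needs $t<n/3$. In that setting Berman, Garay and
Perry~\cite{BGP} reached $\min\{f+2,t+1\}$ rounds with exponential messages. Garay
and Moses~\cite{GM} obtained $\min\{f+5,t+1\}$ rounds at polynomial cost, and
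Abraham and Dolev~\cite{AD} obtained the optimal number at polynomial cost. With
signatures and $t<n/2$, Elsheimy, Loss and Papamanthou achieved $(1+\varepsilon)f$
rounds~\cite{ELP1}, and later $f+O(\sqrt f)$ rounds at polynomial
cost~\cite{ELP2}. Our concern is $t\ge n/2$, and we claim no priority for a
reliable majority.

The closest works are those of Loss and Nielsen~\cite{LN}, who gave the first early
stopping algorithm for all $t<n$, and of Deligios, Klasovita and
Liu-Zhang~\cite{DKL}. Their bounds appear in Table~\ref{t1}. Recent progress on the
communication cost of broadcast with a faulty majority is described in~\cite{CEG}.
Albouy et al.~\cite{AFRT} obtained early decisions for all $t<n$ when the sender is
reliable; with a faulty sender their algorithm may need $t+1$ rounds.

Several of our tools are known. Signature chains come from~\cite{LSP,DS}, the
information gathering tree from~\cite{PSL,BDDS}, and explicit reports of missing
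messages appear in~\cite{LR}. The graph of accusations in
Subsection~\ref{sec:doubling}, and the rule that a party must either forward a
message or accuse, follow the trust graphs of Wan et al.~\cite{WXSD} and the
polarisers of~\cite{LN}. Doubling a guess is familiar from linear search and has
been used for agreement, e.g., in~\cite{BDEG}. Lemma~\ref{lm:pivot} is a standard
argument~\cite{AT,MR}, and chains of overlapping reliable groups were used for
lower bounds in~\cite{GKKO}. To our knowledge, the early evaluation of the tree in
Subsection~\ref{sec:tree}, the order on certificates in
Subsection~\ref{sec:doubling}, and Theorem~\ref{th:stop} are new.

\section{Upper Bounds}
\label{sec:ub}

\subsection{Principles behind the algorithms}
\label{sec:design}

The first three principles have analogues in the conflict resolution of~\cite{search}. The last
contrasts with its use of a reliable majority.

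\vspace*{1.5mm}
\noindent{\em Silence Is a Vote.}
A robot that passes a location without an announcement is counted in~\cite{search}
as voting against it. We make such votes transferable. A party that has nothing to
report, or nothing better than some given value, signs a statement to that effect.

\vspace*{1.5mm}
\noindent{\em Exposed Voters Are Disregarded.}
If a party is found to have cast two different votes, neither one counts. In
particular, a late announcement cannot override an earlier denial by the same
party.

\vspace*{1.5mm}
\noindent{\em Time Buys a Smaller Instance.}
The recurrences of~\cite{search} pay travel time to reduce the number of faulty
robots. In our first algorithm, one round replaces the question of what a party
said by broadcasts among the remaining parties. If that party is faulty, these
instances have one fault fewer.

\vspace*{1.5mm}
\noindent{\em Reliance on One's Own Vote.}
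No number of other votes is sure to include a reliable one. A party therefore
decides only when its own votes make every other outcome impossible.

\vspace*{1.5mm}
As an illustration, suppose that a party $p$ receives $x$ from the sender and hears
everyone echo $x$ in round 2. In the algorithm of~\cite{DS} it cannot decide, since
a faulty party may still reveal a second value signed by the sender. Suppose
instead that each echo is itself broadcast, and is void if its author is found to
have signed two echoes. If $p$ forwards all echoes in round 3, then each of them
will end up as $x$ or void, and $p$'s own will end up as $x$. So $p$ may decide $x$
in round 2. We now carry this out at every depth.

\subsection{An algorithm with the optimal number of rounds}
\label{sec:tree}

\begin{theorem}
\label{th:tree}
For every $t<n$ there is an algorithm solving broadcast with $t$ faults in which,
whenever $f$ parties are faulty, all reliable parties decide by round
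$\min\{f+2,t+1\}$ and stop by round $\min\{f+3,t+1\}$. They send
$O((f+1)n^{f+3})$ signatures in total.
\end{theorem}

\noindent{\em Nodes and claims.}
A {\em node} is a sequence $\sigma$ of distinct parties that starts with $s$ and has
length $|\sigma|\le t+1$. Its last party is its {\em owner}. The {\em root} is
$(s)$. If $|\sigma|\le t$, the children of $\sigma$ are the nodes $\sigma q$ with
$q\notin\sigma$. The sets of {\em claims} at the nodes are
\[
K((s))=V,\qquad K(\sigma q)=K(\sigma)\cup\{\no(\sigma q)\},
\]
where the {\em denial} $\no(\sigma q)$ is a new symbol, meaning that $q$ heard
nothing at $\sigma$. The symbol $\bot$ is not a claim.

A {\em statement} of a claim $c$ at a node $\tau$ is a signature of the owner of
$\tau$ on $(\tau,c)$. If $\tau=\sigma q$ and $c\in K(\sigma)$, it must be
accompanied by a statement of $c$ at $\sigma$. A {\em notice} is a signature of a
party $q\ne s$ on $(\mathrm{stop},j)$. It counts as a statement of $\no(\tau)$ at
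every node $\tau$ owned by $q$ with $|\tau|>j$.

For $p\notin\sigma$, let $m_p(\sigma)$ be the claim that the owner of $\sigma$
states to $p$ at $\sigma$, in round $|\sigma|$ or by an earlier notice. If there is
none, or more than one, let $m_p(\sigma)=\bot$. For $|\sigma|\le t$ put
\[
c_p(\sigma)=\begin{cases}m_p(\sigma)&\text{if }m_p(\sigma)\ne\bot,\\
\no(\sigma p)&\text{otherwise.}\end{cases}
\]

\vspace*{1.5mm}
\noindent{\em Resolving a vote.}
Suppose each child $\sigma q$ of $\sigma$ has an outcome
$o_q\in K(\sigma q)\cup\{\bot\}$. Define $\res_\sigma(o)=c$ if $c$ is the only
element of $K(\sigma)$ that occurs among the $o_q$. If no element or several
different elements of $K(\sigma)$ occur, let $\res_\sigma(o)=\bot$.

At the end of round $r$, a party $p\ne s$ computes a set $P(\sigma)$ of {\em
possible outcomes}. It does so for the nodes of length at most $r+1$ in which $p$
does not occur, except possibly as the owner. We call these nodes {\em visible}.
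\begin{enumerate}
\item[(P1)] If $\sigma=\tau p$, then $P(\sigma)=\{c_p(\tau)\}$.
\item[(P2)] If $p\notin\sigma$ and $|\sigma|=r+1$, then
$P(\sigma)=K(\sigma)\cup\{\bot\}$.
\item[(P3)] If $p\notin\sigma$ and $|\sigma|=t+1\le r$, then
$P(\sigma)=\{m_p(\sigma)\}$.
\item[(P4)] Otherwise,
$P(\sigma)=\{\res_\sigma(o): o_q\in P(\sigma q)\text{ for all }q\notin\sigma\}$.
\end{enumerate}

\vspace*{1.5mm}
\noindent{\bf Algorithm Tree.}
In round 1 the sender states $x$ at the root to everyone, decides $x$ and stops.
Every other party $p$ acts as follows.
\begin{enumerate}
\item In round $j\ge2$, for every node $\sigma p$ of length $j$, it states
$c_p(\sigma)$ at $\sigma p$ to everyone.
\item At the end of the first round $r$ in which $P((s))$ has just one element, it
decides that element.
\item If $r=t+1$, it stops. Otherwise it still performs Step 1 in round $r+1$,
sends the notice $(\mathrm{stop},r+1)$ to everyone in that round, and stops.
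\end{enumerate}

For $r=t+1$ rule (P2) never applies and every set $P(\sigma)$ is a singleton. Hence
all reliable parties decide and stop by round $t+1$.

Fix an execution. A reliable party states exactly one claim at each node $\tau$ it
owns, either explicitly or by its notice. Denote this claim by $\cl(\tau)$. It is
sent to everyone by round $|\tau|$.

Call a node {\em corrupt} if all its parties are faulty, and a {\em frontier} node
if its owner is reliable and all its other parties are faulty. The root is of one
of these two kinds. A corrupt node has length at most $f\le t$, so it has children,
and each of them is again of one of the two kinds. We can therefore define, from
the bottom up,
\[
\val(\sigma)=\begin{cases}\cl(\sigma)&\text{if $\sigma$ is a frontier node,}\\
\res_\sigma\big((\val(\sigma q))_{q\notin\sigma}\big)&\text{if $\sigma$ is
corrupt.}\end{cases}
\]
We will show that everybody decides $\val((s))$. In the next two lemmas, $p\ne s$ is
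a reliable party that has not decided before round $r$, and $P$ denotes its sets at
the end of round $r$.

\begin{lemma}
\label{lm:false}
Let $\sigma$ be a frontier node with $p\notin\sigma$, and let
$B=K(\sigma)\setminus\{\cl(\sigma)\}$. Let $\tau=\sigma w_1\cdots w_k$ be visible,
where $k\ge1$.
\begin{enumerate}
\item $P(\tau)$ contains an element outside $B$.
\item If $r\ge f+2$ and $w_1,\dots,w_{k-1}$ are faulty, then
$P(\tau)\cap B=\emptyset$.
\end{enumerate}
\end{lemma}
\begin{proof} (Lemma~\ref{lm:false})
A statement of a claim in $B$, at $\sigma$ or at a descendant, would contain a
statement of that claim at $\sigma$. No such statement exists, since the owner of
$\sigma$ is reliable. Denials belonging to proper descendants of $\sigma$ are not in
$K(\sigma)$. Thus no value $m_p$ or $c_p$ at $\sigma$ or at a descendant lies in
$B$. This proves both parts when (P1) or (P3) applies to $\tau$.

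We treat the other cases by induction on decreasing length. For Part 1, under (P2)
we have $\bot\in P(\tau)$. Under (P4), choose for each child a possible outcome
outside $B$. The result is one of these outcomes or $\bot$.

For Part 2, all parties of $\tau$ are faulty except for the owner of $\sigma$ and
possibly $w_k$. Hence $|\tau|\le f+2\le r$, and (P2) does not apply. Under (P4)
there are two cases.

{\it Case 1:} $w_k$ is faulty. The induction hypothesis applies to every child of
$\tau$. No child has a possible outcome in $B$, so neither has $\tau$.

{\it Case 2:} $w_k$ is reliable. Then $p$ has received $c'=\cl(\tau)$, which lies in
$K(\tau)\setminus B$, and $P(\tau p)=\{c'\}$ by (P1). So $c'$ occurs in every choice
of outcomes for the children, and $P(\tau)\subseteq\{c',\bot\}$.
\end{proof}

\begin{lemma}
\label{lm:sound}
If $\sigma$ is a visible node that is corrupt or a frontier node, then
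$\val(\sigma)\in P(\sigma)$. If $r\ge f+2$, then $P(\sigma)=\{\val(\sigma)\}$.
\end{lemma}
\begin{proof} (Lemma~\ref{lm:sound})
Under (P2) the first assertion is trivial. This rule does not apply when
$r\ge f+2$, because $|\sigma|\le f+1$.

Under (P1) we have $\sigma=\tau p$ with $|\sigma|\le r+1$. Since $p$ has not decided
before round $r$, it performs Step 1 in round $|\sigma|$. Thus
$\val(\sigma)=\cl(\sigma)=c_p(\tau)$. Under (P3) the node has length $t+1$, so it is
a frontier node and $m_p(\sigma)=\cl(\sigma)$.

Now suppose (P4) applies to a frontier node. Let $c=\cl(\sigma)$ and
$B=K(\sigma)\setminus\{c\}$. Party $p$ has received $c$, so $P(\sigma p)=\{c\}$.
Consequently, every choice of outcomes for the children that avoids $B$ resolves to
$c$. By Lemma~\ref{lm:false} such a choice exists, and when $r\ge f+2$ every choice
avoids $B$.

Finally, if (P4) applies to a corrupt node, both assertions follow from those for
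its children, by induction on decreasing length.
\end{proof}

\begin{proof} (Theorem~\ref{th:tree})
Apply Lemma~\ref{lm:sound} to the root. Every reliable party other than $s$ decides
$\val((s))$, and does so by round $f+2$ as well as by round $t+1$. If $s$ is
reliable, the root is a frontier node and $\val((s))=x$. This gives agreement and
validity. A party stops at most one round after deciding and never after round
$t+1$. Apart from notices, statements are sent only for nodes of length at most
$f+3$. There are $O(n^{f+2})$ such nodes, and each statement has at most $f+3$
signatures and at most $n$ recipients.
\end{proof}

\subsection{An algorithm with polynomial cost}
\label{sec:doubling}

\begin{theorem}
\label{th:doubling}
There is an algorithm solving broadcast with any number $t<n$ of faults in which,
whenever $f$ parties are faulty, all reliable parties decide by round $8f+4$ and
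stop by round $8f+5$. They send $O((f+1)n^4\log n)$ signatures in total, and their
communication and computation are polynomial in $n$ and $\ell$.
\end{theorem}

The algorithm runs in {\em epochs} $e=1,2,\dots$. Epoch $e$ has $2L$ rounds, where
$L=2^e$, and we number them $1,\dots,2L$. The parties spread the best proposal they
know, and then vote that they know nothing better. A party decides if everyone it
remains connected to has voted for a proposal no better than its own. We need not
force the votes to be equal, because of the following order on proposals.

\vspace*{1.5mm}
\noindent{\em Ranks.}
The {\em ranks} of level $0$ are $\bot$ and the elements of $V$, in a fixed total
order with $\bot$ least. A rank of level $e\ge1$ is a pair $(e,\rho)$, where $\rho$
is a rank of level less than $e$. Ranks of higher level are larger. Within a
positive level the order is {\em reversed}:
\[
(e,\rho)>(e,\rho')\quad\text{if and only if}\quad\rho<\rho'.
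\]
The {\em value} of a rank of level $0$ is the rank itself. The value of $(e,\rho)$
is the value of $\rho$.

\vspace*{1.5mm}
\noindent{\em Certificates.}
Parties sign {\em endorsements} of ranks, {\em votes} for ranks, and {\em
accusations} against parties. Each signed item names its type and its epoch. For a
set $A$ of accusations, let $G(A)$ be the complete graph on the parties with an edge
removed whenever $A$ contains an accusation by one endpoint against the other.

A {\em certificate valid for $p$} is defined recursively. For the rank $\bot$ it is
empty. For a rank in $V$ it is the sender's signature on that value. For
$(e,\rho)$ it consists of
\begin{enumerate}
\item a certificate for $\rho$ that is valid for $p$;
\item a set $C$ of parties with $p\in C$, and a set $A$ of accusations of epoch $e$
such that no edge of $G(A)$ leaves $C$;
\item for every $u\in C$, a vote of epoch $e$ by $u$ for some rank at most $\rho$.
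\end{enumerate}
The level and value of a certificate are those of its rank.

\vspace*{1.5mm}
\noindent{\bf Algorithm Doubling.}
Each party $p$ keeps a current rank $\rho_p$ with a certificate valid for $p$.
Initially this rank is $x$ for the sender and $\bot$ for the others. A party that
has not yet decided does the following in epoch $e$. All endorsements, votes and
accusations handled in Steps 1 to 3, other than those inside certificates, must
belong to epoch $e$.
\begin{enumerate}
\item {\em Spreading, in all $2L$ rounds.} In round 1, $p$ sends everyone $\rho_p$
with its certificate and $p$'s endorsement. At the end of round $i$, it considers
the ranks of level less than $e$ that arrived in that round with a certificate
valid for $p$ and with endorsements by at least $i$ distinct parties. If the
largest exceeds $\rho_p$, then $p$ adopts it. In that case, if $i<2L$, it sends
this rank to everyone in round $i+1$, with the certificate, the endorsements
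received, and its own endorsement.

\item {\em Voting.} At the end of round $L$, after Step 1, $p$ signs one vote, for
its current rank. Call this rank $\rho_p^*$. It sets $A_p=\emptyset$ and lets $W_p$
contain just this vote.

\item {\em Collecting, in rounds $L+k$ for $1\le k\le L$.} Party $p$ sends
$(A_p,W_p)$ to everyone. At the end of the round, after Step 1, it examines the pair
$(A,W)$ received from each $w\ne p$. It {\em accepts} the pair if, for every $u$
within distance $k-1$ of $w$ in $G(A)$, the set $W$ contains a vote by $u$ for a
rank at most $\rho_p$. It then adds $A$ to $A_p$ and these votes to $W_p$, keeping
only the lowest vote of each party. If the pair is missing or is not accepted, $p$
signs an accusation against $w$ and adds it to $A_p$.

\item {\em Deciding.} After round $2L$, let $C$ be the component of $p$ in
$G(A_p)$. If $W_p$ contains a vote for a rank at most $\rho^*_p$ by every member of
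$C$, then $p$ decides the value of $\rho_p^*$. It now has a certificate for
$(e,\rho_p^*)$ that is valid for $p$. In round 1 of epoch $e+1$ it sends this rank
and certificate to everyone, with its endorsement for epoch $e+1$, and stops.
\end{enumerate}

Let $H_e$ be the set of reliable parties that have not decided before epoch $e$,
and let $H_0=H_1$. Current ranks never decrease. A reliable party outside $H_e$
signs no vote of epoch $e$.

\begin{lemma}
\label{lm:epoch}
The following hold for every epoch $e$.
\begin{enumerate}
\item If a member of $H_e$ has rank $\rho$ at the start of round $i$, then all
members have rank at least $\rho$ at the end of round $i$. If a reliable party $q$
decided in epoch $e-1$, then all members of $H_e$ have rank at least
$(e-1,\rho_q^*)$ at the end of round 1.
\item No member of $H_e$ accuses another in epoch $e$. For $p\in H_e$ and
$0\le k\le L$, at the end of round $L+k$ the set $W_p$ contains a vote for a rank
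at most $\rho_p$ by every party within distance $k$ of $p$ in $G(A_p)$.
\item A certificate of level at most $e$ is valid for all members of $H_e$ or for
none.
\end{enumerate}
\end{lemma}
\begin{proof} (Lemma~\ref{lm:epoch})
We use induction on $e$. Part 3 is trivial for $e=0$. Assume it for $e-1$, and
recall that $H_e\subseteq H_{e-1}$.

For Part 1, suppose $p\in H_e$ has rank $\rho$ at the start of round $i$. If it
began the epoch with $\rho$, it sent $\rho$ in round 1 with one endorsement.
Otherwise it adopted $\rho$ at the end of some round $j<i$ with at least $j$
endorsements. None of these was its own, since $p$ endorses only its current rank.
So it sent $\rho$ in round $j+1$ with at least $j+1$ endorsements. In both cases the
certificate is valid for all of $H_e$ by the induction hypothesis, and the first
assertion follows. The same reasoning applies to the last message of
$q\in H_{e-1}$.

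For Part 2 we use induction on $k$. For $k=0$, the only party in question is $p$.
Let $k\ge1$. The pair sent by $w\in H_e$ in round $L+k$ contains votes by all
parties within distance $k-1$ of $w$, for ranks at most the rank of $w$ at the start
of that round. By Part 1, every other member of $H_e$ accepts it. Now let $u\ne p$
be within distance $k$ of $p$ in $G(A_p)$ at the end of the round, and let $w$ be
the party after $p$ on a shortest path to $u$. Since $p$ has not accused $w$, it
accepted the pair $(A,W)$ of $w$ in this round. As $A\subseteq A_p$, the graph
$G(A_p)$ is a subgraph of $G(A)$. Thus $u$ is within distance $k-1$ of $w$ in
$G(A)$, and $W$ supplied the required vote.

For Part 3, consider a certificate of level $e$ with sets $C$ and $A$. By Part 2,
the members of $H_e$ are pairwise adjacent in $G(A)$. Hence all or none of them lie
in $C$. Certificates of lower level, including the one nested in this certificate,
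are covered by the induction hypothesis.
\end{proof}

In view of Part 3, we may speak of certificates that are valid for $H_e$ when this
set is nonempty.

\begin{lemma}
\label{lm:lock}
Let $H_e\neq\emptyset$, and let $\pi$ be a rank of level less than $e$ with value
$v$. Suppose that
\begin{enumerate}
\item every member of $H_e$ has rank at least $\pi$ after round 1 of epoch $e$, and
\item every certificate of level less than $e$ and rank at least $\pi$ that is valid
for $H_e$ has value $v$.
\end{enumerate}
Then every reliable party that decides in epoch $e$ or later decides $v$.
\end{lemma}
\begin{proof} (Lemma~\ref{lm:lock})
A certificate for $(e,\rho)$ that is valid for $H_e$ contains a vote by a member of
$H_e$ for a rank at most $\rho$. By the first assumption, $\rho\ge\pi$. It also
contains a valid certificate for $\rho$, so its value is $v$ by the second
assumption. Every decision in epoch $e$ comes with such a certificate and is
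therefore $v$.

If $H_{e+1}\ne\emptyset$, both assumptions hold for $e+1$. The first holds because
ranks never decrease. The second follows from what we have just shown, since a
certificate of level at most $e$ that is valid for $H_{e+1}$ is valid for $H_e$.
The lemma follows by induction.
\end{proof}

\begin{lemma}
\label{lm:live}
If $L=2^e\ge f+2$, then every member of $H_e$ decides in epoch $e$.
\end{lemma}
\begin{proof} (Lemma~\ref{lm:live})
Let $M$ be the largest rank held by a member of $H_e$ during the epoch. Let $i$ be
the first round at whose end some member holds $M$, with $i=0$ if one holds it from
the start. If $i\ge1$, then $M$ was adopted with at least $i$ endorsements. By the
choice of $i$, none of them is by a member of $H_e$. If one is by a reliable party
that decided in epoch $e-1$, then $i=1$ by Lemma~\ref{lm:epoch}(1). Otherwise all
are by faulty parties, and $i\le f$. In every case $i\le L-1$. By
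Lemma~\ref{lm:epoch}(1), all members of $H_e$ hold $M$ at the end of round $L$. They
vote for $M$ and keep it for the rest of the epoch.

Consider $p\in H_e$ at the end of the epoch. By Lemma~\ref{lm:epoch}(2), it has a
vote for a rank at most $M=\rho_p^*$ by every party within distance $L$ in $G(A_p)$.
It remains to show that its component contains no other party. If it did, there
would be a party at each of the distances $2,\dots,L$ from $p$. These $L-1$ parties
have signed votes of epoch $e$. None is in $H_e$, because the other members of $H_e$
are adjacent to $p$. So all of them are faulty, which contradicts $L-1>f$.
\end{proof}

\begin{proof} (Theorem~\ref{th:doubling})
If the sender is reliable, only $\bot$ and $x$ have certificates of level $0$, and
all reliable parties hold $x$ after round 1. Lemma~\ref{lm:lock} with $e=1$ and
$\pi=x$ gives validity.

For agreement, let $e$ be the first epoch in which a reliable party $p$ decides,
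and put $\pi=(e,\rho_p^*)$. Every certificate for a rank $(e,\rho)$ that is valid
for $H_e$ contains the only vote of $p$ in epoch $e$, so $\rho\ge\rho_p^*$. Because
the order is reversed, $(e,\rho)\le\pi$. Thus $\pi$ is the largest rank of level at
most $e$ with a certificate valid for $H_e$. The same holds for the rank produced by
any other reliable party deciding in epoch $e$, so all these parties decide the
value of $\pi$. If $H_{e+1}\ne\emptyset$, its members adopt $\pi$ in round 1 of
epoch $e+1$ by Lemma~\ref{lm:epoch}(1). Lemma~\ref{lm:lock} then shows that all
later decisions are also the value of $\pi$.

The first epoch with $L\ge f+2$ has $L\le2f+2$. It ends in round $4L-4\le8f+4$ of
the execution. By Lemma~\ref{lm:live} all reliable parties have decided by then, and
they stop one round later at the latest. There are $O(\log n)$ epochs, and each
level of a certificate needs $O(n^2)$ signatures. Hence each of the $O((f+1)n^2)$
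messages carries $O(n^2\log n)$ signatures, on strings of polynomial length. The
computation consists of verifying signatures, comparing ranks and finding
distances.
\end{proof}

\section{Lower Bounds}
\label{sec:lb}

Fix an algorithm solving broadcast with $t$ faults, where $1\le t\le n-2$. The {\em
view} of a party consists of its input, if any, and the messages it has received. A
party {\em crashes} in a round if it sends a subset of its messages in that round
and nothing afterwards. A {\em $k$-execution} has at most $k$ faulty parties, each
of which crashes in one of the first $k$ rounds and is correct until then. The {\em
state} of a party after a round is its view, or the symbol ``crashed''. The states
after round $k$ determine the decision reached in a $k$-execution.

We include the following standard lemma, and the known bound that it implies,
because the new bound uses the same construction.

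\begin{lemma}
\label{lm:pivot}
For $0\le k\le t$ there are two $k$-executions with different decisions, and a party
$z$, such that every party other than $z$ has the same state after round $k$ in
both.
\end{lemma}
\begin{proof} (Lemma~\ref{lm:pivot})
For $k=0$, take two different inputs and $z=s$. Suppose $E$, $E'$ and $z$ work for
some $k<t$. Form a sequence of executions starting with $E$. If $z$ has not crashed
in $E$, first let it crash in round $k+1$ after sending all its messages, and then
withdraw these messages one at a time. Form a second sequence from $E'$ in the same
way.

All of these are $(k+1)$-executions. Two consecutive ones differ after round $k+1$
in the state of at most one party. In the last execution of each sequence, $z$ has
crashed and sends nothing in round $k+1$. These two executions have the same states
after round $k+1$, and hence the same decision. Since $E$ and $E'$ have different
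decisions, so do two consecutive executions in one of the sequences.
\end{proof}

Let $f\le t-1$, and take $E$, $E'$ and $z$ from Lemma~\ref{lm:pivot} with $k=f$.
Let $Z$ consist of $z$ and the crashed parties, and let $U$ be the set of all other
parties. Then $|Z|\le f+1\le t$. The members of $U$ have the same views after round
$f$ in $E$ and $E'$, so they send the same messages in rounds $1,\dots,f+1$ of both.
This has the following consequence.
\begin{quote}
$(*)$ Suppose all reliable parties belong to $U$ and send these common messages in
rounds $1,\dots,f+1$. Then the faulty parties can produce, on time, every message
that they would send in rounds $1,\dots,f+2$ of $E$ or of $E'$.
\end{quote}
Indeed, they can run two copies of themselves, one for each execution, and give
both copies the messages of the reliable parties.

\begin{lemma}[cf.~\cite{DRS}]
\label{lm:decide}
If $1\le t\le n-2$ and $f\le t$, then $D(n,t,f)\ge\min\{f+2,t+1\}$.
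\end{lemma}
\begin{proof} (Lemma~\ref{lm:decide})
The case $f=t$ follows from the case $f=t-1$, so let $f\le t-1$. Suppose the
reliable parties decide by round $f+1$ in both $E$ and $E'$. Choose distinct
$p,p'\in U$, which is possible since $|U|\ge n-t\ge2$. Let the parties of $Z$ be
faulty and behave as in $E$ for $f$ rounds. In round $f+1$ they send $p$ their
messages from $E$, and send $p'$ their messages from $E'$, as $(*)$ permits. Then
$p$ and $p'$ decide differently, a contradiction.
\end{proof}

The next theorem shows that the extra round in Step 3 of Algorithm Tree cannot be
avoided.

\begin{theorem}
\label{th:stop}
If $t\le n-2$ and $0\le f<2t-n$, then $S(n,t,f)=f+3$.
\end{theorem}
\begin{proof} (Theorem~\ref{th:stop})
The assumptions imply $f\le t-3$, so Theorem~\ref{th:tree} gives the upper bound.
For the lower bound, suppose the reliable parties stop by round $f+2$ in both $E$
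and $E'$. Put $h=n-t\ge2$. Since $|U|\ge n-f-1\ge2h$, we can choose disjoint sets
$\{p\}$, $X$, $Y$, $\{p'\}$ in $U$ with $|X|=|Y|=h-1$. We prescribe the views of
these $2h$ parties.
\begin{enumerate}
\item In rounds $1,\dots,f$ they receive what they receive in both $E$ and $E'$.
\item In round $f+1$, the members of $\{p\}\cup X$ receive what they receive in $E$,
and the members of $Y\cup\{p'\}$ receive what they receive in $E'$.
\item In round $f+2$, party $p$ receives what it receives in $E$, and $p'$ receives
what it receives in $E'$. They have therefore stopped by the end of this round,
with different decisions.
\item From round $f+2$ on, each member of $X\cup Y$ receives from each of the $2h$
parties the message that the algorithm prescribes for that party's view. It
receives nothing from anyone else.
\end{enumerate}
Let $H$ be any of the three sets
\[
\{p\}\cup X,\qquad X\cup Y,\qquad Y\cup\{p'\}.
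\]
We claim that there is an execution in which $H$ is the set of reliable parties and
its members have the prescribed views. Since $|H|\ge h$, this execution has at most
$t$ faulty parties.

First consider messages between members of $H$. Up to round $f+1$ they are the
messages common to $E$ and $E'$, as the algorithm requires. After round $f+1$ the
members of $X$ have their views from $E$, so what they send to $p$ in round $f+2$
agrees with Item 3. The same holds for $Y$ and $p'$ with $E'$. All other messages to
members of $H$ that have not stopped are correct by Item 4.

Now consider messages from outside $H$. Up to round $f+2$, each is a message of $E$
or of $E'$, and the faulty parties can produce it by $(*)$. Later messages come only
from $(X\cup Y)\setminus H$. The faulty parties produce them by running the
algorithm on the prescribed views of those parties. They know these views, which
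consist of their own simulated messages and the messages sent by $H$ to those
parties. This proves the claim.

Agreement in the three executions forces $p$ to decide as $X$ does, $X$ as $Y$ does,
and $Y$ as $p'$ does. Since $X$ and $Y$ are nonempty, this contradicts Item 3.
\end{proof}

Together, Theorem~\ref{th:tree}, Lemma~\ref{lm:decide} and Theorem~\ref{th:stop}
give all entries of Table~\ref{t2}.

\section{Discussion}

We have shown that a faulty majority does not delay decisions in broadcast with
signatures: $\min\{f+2,t+1\}$ rounds suffice for every $t<n$. It does delay
stopping, by exactly one round when $t\le n-2$ and $f<2t-n$. We have also shown
that a number of rounds linear in $f$ can be achieved at polynomial cost for every
$t<n$.

We have not obtained the exact number of rounds and polynomial cost in a single
algorithm. For $t<n/3$ this was done in~\cite{AD}, more than twenty years after the
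exponential solution of~\cite{BGP}, and its analogue for a faulty majority is the
main problem left open. It also remains to close the gap of one round in the
stopping time for $2t-n\le f\le t-2$.

\end{document}
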